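\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\End}{\opname{End}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\proj}{\opname{proj}}
\newcommand{\rad}{\opname{rad}}
\newcommand{\soc}{\opname{soc}}
\newcommand{\rk}{\opname{rk}}
\newcommand{\HH}{\opname{HH}}
\newcommand{\HC}{\opname{HC}}
\newcommand{\HP}{\opname{HP}}
\newcommand{\THH}{\opname{THH}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\ch}{{\mathcal H}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
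\newcommand{\tH}{\widehat{H}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\od}{\mathrm{od}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\del}{\partial}

\begin{document}

\title{Periodic 2-Calabi--Yau tilted algebras are Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ct$ be an algebraic 2-Calabi--Yau triangulated category over an algebraically closed field of characteristic zero, with a cluster-tilting object whose endomorphism algebra $A$ is self-injective with Nakayama automorphism of finite order. It is shown that $\ct$ is the cluster category of a quiver with potential. Thus Amiot's conjecture holds for these categories in its original form, with no Calabi--Yau structure assumed on an enhancement. In particular, a basic symmetric algebra without simple blocks is Jacobian if and only if it is isomorphic to its fourth syzygy as a bimodule. The potential is obtained from a theorem on the cyclic homology of symmetric algebras of period four, which is proved by reduction to positive characteristic.\\
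{\bf MSC 2020 classification:} 16E40, 16G10, 18G80, 19D55.\\
{\bf Keywords:} cluster-tilting object, self-injective quiver with potential, periodic algebra, 2-term complex, cyclic homology.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. Let $\ct$ be a Hom-finite, idempotent-complete, algebraic triangulated $k$-category which is \emph{2-Calabi--Yau}, in the sense that there is a bifunctorial isomorphism $D\Hom_\ct(X,Y)\cong\Hom_\ct(Y,\Sigma^2X)$. Let $M$ be a basic cluster-tilting object and $A=\End_\ct(M)$. Algebras of this form are called \emph{2-Calabi--Yau tilted}. Amiot \cite[Question 2.20]{Amiot11} asked whether $A$ is the Jacobian algebra of a quiver with potential $(Q,W)$, and whether $\ct$ is the cluster category $\cc_{(Q,W)}$. The positive answer is known as Amiot's conjecture \cite[Conjecture 1.1]{KalckYang}. Keller and Reiten \cite{KellerReiten} had settled the case where $A$ is hereditary. Building on work of Van den Bergh \cite{VandenBergh}, Keller and Liu \cite{KellerLiu} proved a variant in which a dg enhancement of $\ct$ is assumed to carry a right 2-Calabi--Yau structure; see also \cite{Tomonaga}. Such a structure is a non-degenerate class in cyclic cohomology, and Serre duality in $\ct$ does not supply one.

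Suppose now that $A$ is self-injective. Yang \cite[Theorem 1.2]{Yang} showed that $\ct$ is then equivalent to the homotopy category $\ch^{[-1,0]}(\proj A)$ of 2-term complexes. He deduced Amiot's conjecture for standard connected categories with finitely many indecomposable objects, provided that $A$ is already known to be Jacobian. By a theorem of Jasso and Muro \cite{JassoMuro}, only this last proviso is needed. So the problem is to construct a potential. Our main result does this.

\begin{theorem}[Theorem~\ref{thm:amiot}]\label{thm:main-1}
Assume that $A$ is self-injective and that its Nakayama automorphism has finite order in the group of outer automorphisms. Then there is a Jacobi-finite quiver with potential $(Q,W)$ and a triangle equivalence $\cc_{(Q,W)}\to\ct$ taking the canonical cluster-tilting object to $M$. In particular $A\cong\widehat{J}(Q,W)$.
\end{theorem}

The hypothesis holds if $A$ is symmetric. For a 2-Calabi--Yau tilted algebra without simple blocks, it says exactly that $A$ is periodic as a bimodule. No grading and no restriction on the representation type are involved. We also obtain a homological characterisation of the Jacobian algebras in question. Put $A^\vee=\Hom_{A^e}(A,A^e)$.

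\begin{theorem}[Theorem~\ref{thm:characterisation}]\label{thm:main-2}
Let $A$ be a basic self-injective algebra whose Nakayama automorphism has finite order in the group of outer automorphisms. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $A$ is the complete Jacobian algebra of a quiver with potential;
\item[(ii)] $A$ is 2-Calabi--Yau tilted;
\item[(iii)] $\Omega^4_{A^e}(A)\cong A^\vee$ in the stable category of bimodules;
\item[(iv)] $\ch^{[-1,0]}(\proj A)$ has an algebraic 2-Calabi--Yau triangle structure for which $A$ is a cluster-tilting object.
\end{itemize}
\end{theorem}

The new implication is (iii)$\Rightarrow$(i). For symmetric algebras it says that \emph{every symmetric algebra whose period divides four is Morita equivalent to a Jacobian algebra}. This fails in positive characteristic \cite{Ladkani}. Nor can (iii) be weakened to 4-periodicity of the simple modules: the algebras of Enomoto \cite{Enomoto} have this property and are not Jacobian \cite{BHS}. We do not treat Nakayama automorphisms of infinite order, and we do not know whether they occur for 2-Calabi--Yau tilted algebras.

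\medskip
Condition (iii) gives a class in $\HH_3(A)$, and a potential is essentially a preimage of such a class under Connes' map $\HC_2(A)\to\HH_3(A)$. Both theorems are deduced from the following one.

\begin{theorem}[Theorem~\ref{thm:cyclic}]\label{thm:main-3}
Let $A$ be a symmetric algebra with $\Omega^4_{A^e}(A)\cong A$.
\begin{itemize}
\item[(a)] If $n$ is odd, the kernel of $B\colon\HH_n(A)\to\HH_{n+1}(A)$ is the image of $\HC_{n-1}(A)\to\HH_n(A)$.
\item[(b)] $\HH_3(A)$ is the sum of the images of $\HC_2(A)$ and of $\HH_3(A,\rad A)$.
\end{itemize}
\end{theorem}

The proof studies the spectral sequence from Hochschild to periodic cyclic homology. Its first page is periodic, but its differentials are not. We cut it into pieces of length four and proceed in two steps.
\begin{itemize}
\item[-] The differentials become periodic modulo any prime. Together with Goodwillie's theorem, this shows that all but finitely many pieces are acyclic, and that $B$ is an affine function of the index of the piece (Section~\ref{s:period-four}).
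\item[-] A longer differential leaving an odd degree would remove part of the $p$-torsion in periodic cyclic homology over $\Z_p$. The cyclotomic Frobenius shows that all of this torsion is present (Section~\ref{s:frobenius}).
\end{itemize}

The use of the Frobenius in the second step is modelled on the proofs of noncommutative Hodge-to-de Rham degeneration by Kaledin \cite{Kaledin} and Mathew \cite{Mathew}. The version with coefficients in a perfect bimodule is close to the work of Lipshitz and Treumann \cite{LipshitzTreumann}. Those results concern homologically smooth algebras and do not apply to $A$. The relevance of Connes' operator and of the periodicity class to the Calabi--Yau property of $\ct$ was shown by Jasso and Muro \cite{JassoMuroII}.

\medskip
\noindent{\it Notation.}
Algebras over $k$ are finite-dimensional, except for path algebras. Complexes are graded homologically. We write $\T$ for the circle group, $C_p\subset\T$ for its subgroup of order $p$, and $(-)^{tG}$ for the Tate construction \cite{NikolausScholze}. An interval $[a,b]$ consists of integers.

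\section{Mixed complexes}\label{s:mixed}

In this section we collect the standard facts on cyclic homology that will be used. Let $R$ be a commutative ring and $A$ an $R$-algebra which is free of finite rank. Let $C$ be the Hochschild complex of $A$ over $R$. Connes' operator $B$ makes it an object of $\cd(R)$ with an action of $\T$. We assume that all the modules $H_n=\HH_n(A)$ are free.

\subsection{The minimal model}\label{ss:minimal}

The complex $C$ contracts onto its homology. The perturbation lemma yields maps
\[
\del_r\colon H_n\longrightarrow H_{n+2r-1}\quad(r\geq1),\qquad \del_1=B,
\]
such that $\del=\sum_r\del_r$ has square zero on $\prod_nH_n$. This $\Z/2$-graded complex computes $\HP(A)$, and its formation commutes with base change. A class in $\HC_n(A)$ is represented by an element $y\in H_n\oplus H_{n-2}\oplus\cdots$ such that $\del y$ has no component of degree less than $n$. Connes' map $\HC_n(A)\to H_{n+1}$ sends this class to the component of $\del y$ of degree $n+1$.

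For a direct summand $U$ of $H_m$, let $\tau^U_{\geq m}C$ be the fibre of $\tau_{\geq m}C\to(H_m/U)[m]$. It inherits an action of $\T$, and its periodic homology is computed by the subcomplex $U\oplus\prod_{n>m}H_n$. The cofibres of the natural maps between such truncations correspond to quotients of these subcomplexes. In particular, for a finite interval $I$, the subquotient $H_I=\bigoplus_{n\in I}H_n$ computes the periodic homology of the truncation $\tau_IC$.

Let $R\to F$ be a homomorphism to a field. We write $r_F(I)$ for the rank of $\del$ on $H_I\otimes F$, and $r^\od_F(I)$ for the rank of its restriction to the odd part. Since $\del$ raises degrees, we have
\begin{align}
r^\od_F(I)&\geq\textstyle\sum_ir^\od_F(I_i)\quad\text{for disjoint subintervals $I_i$ of $I$},\label{eq:superadditive}\\
r^\od_F([a,b])&=\textstyle\sum_{c\in[a,b]\text{ odd}}\big(r_F([c,b])-r_F([c+1,b])\big).\label{eq:odd-rank}
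\end{align}

\subsection{The Tate construction}

Let $X$ be a perfect complex of $R$-modules with an action of $\T$. Then $\pi_*X^{t\T}=\HP_*(X)$ is a module over $R[t^{\pm1}]$, with $t$ of degree $-2$. We use $t$ to regard it as $\Z/2$-graded. By \cite[Lemma IV.4.12]{NikolausScholze}, $X^{tC_p}$ is the cofibre of multiplication by $p$ on $X^{t\T}$.

\begin{lemma}\label{lem:tate}
\mbox{}
\begin{itemize}
\item[(a)] If $R$ is a field of characteristic $p$, then $\dim\HP_\ev(X)+\dim\HP_\od(X)$ depends only on the underlying action of $C_p$.
\item[(b)] If $R=\Z_p$, then $\pi_*X^{tC_p}=\HP_*(X\otimes\F_p)$. The degree one operator defined by the residual action of $\T/C_p$ is $\pm t^{-1}\beta$, where $\beta$ is the Bockstein operator.
\end{itemize}
\end{lemma}
\begin{proof}
In (a) the sum is $\dim\pi_0X^{tC_p}$. For (b), the circle bundle $BC_p\to B\T$ has Euler class $pt$. So there is a Gysin triangle
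\[
X^{h\T}[-2]\xrightarrow{\ pt\ }X^{h\T}\longrightarrow X^{hC_p}\longrightarrow X^{h\T}[-1].
\]
The operator of the residual circle is the third map followed by the shift of the second one. Now invert $t$.
\end{proof}

\subsection{Cyclic tensor powers}\label{ss:powers}

For $N\in\cd(A^e)$, rotation of the factors gives a functorial action of $C_p$ on the Hochschild complex $C(A,N^{\otimes p})$, where the tensor power is the derived one over $A$. For $N=A$ this is the restriction of the action of $\T$ on $C$, by edgewise subdivision. The functor
\[
G(N)=C(A,N^{\otimes p})^{tC_p}
\]
is exact, because the cross terms of the $p$-th power are induced from the trivial group. See \cite[Chapter III]{NikolausScholze} and \cite{KMN}.

Let $f\colon A\to A[m]$ represent a Hochschild cohomology class of even degree $m$. As $C_p$ acts trivially on $R[m]^{\otimes p}$, the map $f^{\otimes p}$ induces a $C_p$-equivariant map
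\begin{equation}\label{eq:power}
C\longrightarrow C[mp].
\end{equation}
On homology it is the cap product with $f^p$.

\section{Symmetric algebras of period four}\label{s:period-four}

In this section we filter the minimal model of a symmetric algebra of period four, show that almost all graded pieces are acyclic, and normalise the periodicity class.

\smallskip
In this section and the next, $A$ is a symmetric $k$-algebra, with symmetrising form $\varphi$, such that $\Omega^4_{A^e}(A)\cong A$. Thus $A$ has no simple blocks, and $\soc A\subseteq\rad A$. We do not assume that $A$ is basic or connected.

\subsection{Tate--Hochschild cohomology}\label{ss:tate-hochschild}

Put $\tH^n=\underline{\Hom}_{A^e}(\Omega^nA,A)$ for $n\in\Z$. We use the following results of Wang \cite{Wang} and Rivera--Wang \cite{RiveraWang}, valid for every symmetric algebra.
\begin{itemize}
\item[(T1)] $\tH^*$ is a graded commutative algebra. For $n\geq1$ we have $\tH^n=\HH^n(A)$ and $\tH^{-1-n}=H_n$. Moreover $\tH^0$ is a quotient of the centre $Z(A)$, and $\tH^{-1}$ is the kernel of the map $H_0\to Z(A)$, $a\mapsto\sum_ib_iab_i^*$, where $(b_i)$ and $(b_i^*)$ are dual bases. The product extends the cup and cap products, up to sign.
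\item[(T2)] There is a perfect associative pairing $\tH^n\times\tH^{-1-n}\to k$. For $n=0$ it is induced by $(z,a)\mapsto\varphi(za)$.
\item[(T3)] $\tH^*$ is a Batalin--Vilkovisky algebra. Its operator $\Delta$ is $\pm B$ in negative degrees, zero in degree $0$, and $\pm$ the transpose of $B$ in positive degrees. In particular, $\Delta$ is self-adjoint up to sign.
\end{itemize}

Let $V\subseteq H_0$ be the image of $\rad A$. For $a\in\rad A$ and $y\in A$, the scalar $\varphi(y\sum_ib_iab_i^*)$ is the trace of the nilpotent map $x\mapsto yxa$. Hence $V\subseteq\tH^{-1}$, and $V$ is a $Z(A)$-submodule. Put
\[
L=\tH^{-1}/V,\qquad l=\dim L,
\]
and let $\pi\colon\tH^{-1}\to L$ be the projection. Let $\fs\subseteq\tH^0$ be the image of $Z(A)\cap\soc A$. Then $\fs$ is the annihilator of $V$ for the pairing, so $\pi$ is the transpose of the inclusion of $\fs$. Moreover $\fs^2=0$ and $\fs\tH^{-1}\subseteq V$.

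By hypothesis there is an invertible element $\eta\in\tH^4$. Put $\zeta=\eta^{-1}$ and $\Delta_j=\zeta^{-j}\Delta\zeta^j$ for $j\in\Z$. Since $\Delta$ is a differential operator of order two, the difference $\Delta_{j+2}-2\Delta_{j+1}+\Delta_j$ is multiplication by an element $\theta\in\tH^{-1}$ independent of $j$. Therefore
\begin{equation}\label{eq:quadratic}
\Delta_j=\Delta+jD+\tbinom{j}{2}\theta,\qquad\text{where }D=\Delta_1-\Delta.
\end{equation}
By (T2) and (T3), the transpose of $\Delta_j$ is $\pm\Delta_{-j}$. For $j\geq0$ and $n\geq1$, the operator $\Delta_j$ on $\tH^{-1-n}$ is identified, up to sign, with $B$ on $H_{4j+n}$. The same holds for $n=0$ and $n=-1$ if $j\geq1$. The \emph{generic rank} of a linear map depending polynomially on $j$ is its rank for all but finitely many $j$.

\subsection{The filtration}\label{ss:filtration}

The cap product with $\eta^j$ identifies $H_{4j}$ with $\tH^{-1}$ for $j\geq1$. Let $V_j\subseteq H_{4j}$ correspond to $V$, and put $V_0=V$. These subspaces do not depend on $\eta$. Define subcomplexes of the minimal model by
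\[
T_j=V_j\oplus\prod_{n>4j}H_n\qquad(j\geq0).
\]
The quotients
\[
E_j=T_j/T_{j+1}=V_j\oplus H_{4j+1}\oplus H_{4j+2}\oplus H_{4j+3}\oplus(H_{4j+4}/V_{j+1})
\]
all have the same dimension $w$. The complex $T_0$ computes the periodic cyclic homology of $A$ relative to its radical. So by Goodwillie's theorem \cite{Goodwillie},
\begin{equation}\label{eq:goodwillie}
T_0\text{ is acyclic.}
\end{equation}

The class $\eta$ is represented by an exact sequence of bimodules
\begin{equation}\label{eq:period}
0\longrightarrow A\longrightarrow P_3\longrightarrow P_2\longrightarrow P_1\longrightarrow P_0\longrightarrow A\longrightarrow0
\end{equation}
with the $P_i$ projective. Choose a finitely generated subring $R\subset k$ and a free $R$-form $A_R$ of $A$ over which this sequence and $V$ are defined. Splicing copies of \eqref{eq:period} gives a periodic projective resolution of $A_R$. So the cap product $\HH_{n+4}(A_R)\to\HH_n(A_R)$ is bijective for $n\geq1$ and injective for $n=0$. After inverting one element of $R$, we may assume that all $\HH_n(A_R)$ are free, and that the $V_j$ come from free direct summands which are identified by the cap product. We choose the minimal model over $R$. For a homomorphism $R\to F$ to a field, put
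\[
e_F(a,m)=\dim_F H\big((T_a/T_{a+m})\otimes_RF\big)\qquad(a\geq0,\ m\geq1),
\]
and write $e(a,m)=e_k(a,m)$.

\begin{lemma}\label{lem:periodic}
Let $F$ have characteristic $p>0$ and let $j$ be a positive multiple of $p$. Then $e_F(a+j,m)=e_F(a,m)$. Moreover, $r^\od_F(I+4j)=r^\od_F(I)$ for every finite interval $I$ of positive integers.
\end{lemma}
\begin{proof}
Work over $F$ and apply \eqref{eq:power} to $f=\eta^{j/p}$. We obtain a $C_p$-equivariant map $C\to C[4j]$. It induces isomorphisms $H_{n+4j}\to H_n$ for $n\geq1$ and $V_{a+j}\to V_a$ for $a\geq0$. Hence it induces $C_p$-equivariant equivalences
\[
\tau^{V_{a+j}}_{\geq4a+4j}C\simeq(\tau^{V_a}_{\geq4a}C)[4j],\qquad \tau_{I+4j}C\simeq(\tau_IC)[4j].
\]
The first family is compatible with the maps between truncations. Lemma~\ref{lem:tate}(a) now gives the first assertion, and also $r_F(I+4j)=r_F(I)$ for all $I$. The second assertion follows from \eqref{eq:odd-rank}.
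\end{proof}

\begin{lemma}\label{lem:stable}
Fix $m$ and let $\epsilon(m)$ be the minimum of the numbers $e(a,m)$, $a\geq0$. Then $e(a,m)=\epsilon(m)$ for all sufficiently large $a$.
\end{lemma}
\begin{proof}
Call $a$ good if $e(a,m)=\epsilon(m)$, and let $a$ be good. Invert in $R$ a non-zero minor of maximal size of the differential of $T_a/T_{a+m}$. For all primes $p$ outside a finite set $S_a$, the resulting ring maps to a field $F$ of characteristic $p$, and $e_F(a,m)=e(a,m)$. If such a prime divides $j>0$, then
\[
e(a+j,m)\leq e_F(a+j,m)=e_F(a,m)=\epsilon(m)
\]
by semicontinuity of rank and Lemma~\ref{lem:periodic}. So $a+j$ is good.

In particular there are two good integers $a_0<a_1$. If $a>a_1$ is not good, then all prime factors of $a-a_0$ and of $a-a_1$ lie in $S_{a_0}\cup S_{a_1}$. By a theorem of P\'olya \cite{Polya}, only finitely many pairs of positive integers with prime factors in a given finite set have a given non-zero difference.
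\end{proof}

\subsection{Acyclicity}

\begin{proposition}\label{prop:acyclic}
For all sufficiently large $j$, the complexes $E_j$ and $T_0/T_j$ are acyclic over $k$.
\end{proposition}
\begin{proof}
A complete filtered complex over a field with finite-dimensional graded pieces is a product of filtered complexes of dimension one or two; this is the usual normal form \cite{Barannikov}, which can be read off from the spectral sequence. By \eqref{eq:goodwillie}, only acyclic factors of dimension two occur in $T_0$. We call them \emph{bars}. A bar has two ends $x\leq y$, the indices of the graded pieces containing its generator and the differential of that generator. Its length is $y-x$. The number $e(a,m)$ counts the bars with exactly one end in $[a,a+m-1]$. So the number of bars with both ends in this interval is $(mw-e(a,m))/2$.

By inclusion--exclusion and Lemma~\ref{lem:stable}, for each $\lambda\geq0$ the number of bars with ends $x$ and $x+\lambda$ takes a constant value $n_\lambda$ for large $x$. As $\dim E_x=w$, we have $2\sum_\lambda n_\lambda\leq w$. Hence there is $\Lambda$ such that $n_\lambda=0$ for $\lambda>\Lambda$. Call a bar long if its length exceeds $\Lambda$. For $m>\Lambda$, computing $e(a,m)$ for large $a$ gives
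\begin{equation}\label{eq:epsilon}
\epsilon(m)=mw-2\sum_\lambda(m-\lambda)n_\lambda.
\end{equation}
For large $m$, the number of bars inside $[0,m-1]$ which are not long is $\sum_\lambda(m-\lambda)n_\lambda+c$, where $c$ is independent of $m$. Since $e(0,m)\geq\epsilon(m)$, there are at most $-c$ long bars inside $[0,m-1]$. So there are only finitely many long bars altogether.

It follows that $w=2\sum_\lambda n_\lambda$, and \eqref{eq:epsilon} becomes $\epsilon(m)=2\sum_\lambda\lambda n_\lambda$. On the other hand, no bar has a negative end. So for large $m$ the number $e(0,m)$ counts the bars with $x<m\leq y$, and equals $\sum_\lambda\lambda n_\lambda$. The inequality $e(0,m)\geq\epsilon(m)$ now forces $n_\lambda=0$ for all $\lambda>0$. Thus only finitely many bars have positive length, which is the assertion.
\end{proof}

\subsection{Normalising the periodicity class}

\begin{lemma}\label{lem:top}
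\mbox{}
\begin{itemize}
\item[(a)] For large $j$, the maps $\Delta_j$ and $\pi\Delta_j$ have the same kernel on $\tH^0$, and $\pi\Delta_j\colon\tH^0\to L$ is surjective.
\item[(b)] The map $\pi D\colon\fs\to L$ is surjective.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take $j$ large. Let $x\in H_{4j-1}$ satisfy $Bx\in V_j$. Then $\del x\in T_j$ gives a cycle of $E_j$, hence a boundary. Boundaries in $E_j$ have no component in $V_j$, so $Bx=0$. This proves the first assertion.

For the second one, write $U_0,\ldots,U_4$ for the five summands of $E_j$, in order of increasing degree. Let $u_i$ be the rank of $B\colon U_i\to U_{i+1}$. We have to show that $u_3=l$. Acyclicity of $E_j$ gives exact sequences
\begin{gather*}
U_1\xrightarrow{B}U_2\xrightarrow{B}U_3,\\
0\longrightarrow BU_0\longrightarrow\ker(B|_{U_1})\xrightarrow{\ \del_2\ }U_4/BU_3\longrightarrow0.
\end{gather*}
Therefore $\dim U_2=u_1+u_2$ and $\dim U_1=u_0+u_1+l-u_3$. By (T2) and periodicity, $\dim U_1=\dim U_2$. So it suffices to show that $u_0=u_2$.

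As $E_{j-1}$ is acyclic, every element of $H_{4j}/V_j$ is represented by the component of degree $4j$ of a boundary which has no components of lower degree. Such a component is killed by $B$. Hence $u_0$ is the rank of $B$ on the whole of $H_{4j}$, that is, the generic rank of $\Delta_j$ on $\tH^{-1}$. By periodicity this is the generic rank of $\Delta_j$ on $\tH^3$. By transposition it is the generic rank of $\Delta_j$ on $\tH^{-3}$, which is $u_2$.

(b) By (a), both $\Delta_j$ and $\pi\Delta_j$ have generic rank $l$ on $\tH^0$. Transposing the second statement, $\Delta_j|_\fs$ has generic rank $l$. So for large $j$ we have $\Delta_j(\fs)=\Delta_j(\tH^0)$, and hence $\pi\Delta_j(\fs)=L$. Since $\Delta$ vanishes on $\tH^0$ and $\theta\fs\subseteq V$, formula \eqref{eq:quadratic} gives $\pi\Delta_j=j\pi D$ on $\fs$.
\end{proof}

\begin{proposition}\label{prop:normal}
The class $\eta$ can be chosen so that $\theta=0$. For such a choice, $D\colon\tH^0\to\tH^{-1}$ has rank $l$, and $\tH^0=\ker(D|_{\tH^0})+\fs$.
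\end{proposition}
\begin{proof}
Let $\omega\in\fs$ and replace $\zeta$ by $\zeta(1+\omega)$. As $\omega^2=0$, the operator $\Delta_j$ is replaced by $\Delta'_j=(1-j\omega)\Delta_j(1+j\omega)$. Using $\fs\tH^{-1}\subseteq V$ we find
\[
\pi\Delta_j'(1)=j\,\pi D(1)+\tbinom j2\pi\theta+j^2\,\pi D(\omega).
\]
By Lemma~\ref{lem:top}(b) we can choose $\omega$ so that the coefficient of $j^2$ vanishes. So we may assume that $\theta\in V$. Then $\pi\Delta_j=j\pi D$ on the whole of $\tH^0$.

Lemma~\ref{lem:top} applies to the new $\eta$ as well. By part (b) we have $\tH^0=\ker(\pi D)+\fs$. In particular there is a unit $z\in1+\fs$ with $\pi D(z)=0$. By part (a),
\[
0=\Delta_j(z)=jD(z)+\tbinom j2\theta z
\]
for all large $j$. Hence $\theta z=0$, and so $\theta=0$. Now $\Delta_j=jD$ on $\tH^0$, and part (a) shows that $D$ has rank $l$ and the same kernel as $\pi D$.
\end{proof}

\section{The Frobenius and cyclic homology}\label{s:frobenius}

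In this section we give a lower bound for the $p$-torsion in periodic cyclic homology and use it to prove Theorem~\ref{thm:main-3}.

\smallskip
Choose $\eta$ as in Proposition~\ref{prop:normal}, and then choose $R$ as in Section~\ref{ss:filtration}. Put $q=\dim H_0$.

\subsection{A lower bound for torsion}

\begin{proposition}\label{prop:frobenius}
Let $R\to\Z_p$ be an injective homomorphism, and let $K\geq1$ satisfy $4K\leq2p-4$. For $I=[0,4Kp-1]$ we have
\[
r^\od_k(I)-r^\od_{\F_p}(I)\ \geq\ \sum_{\substack{n\text{ odd}\\ n\leq4K-3}}\rk_{\F_p}(B|_{H_n})\ -\ q.
\]
\end{proposition}
\begin{proof}
In this proof $A$, $C$ and $H_n$ denote the corresponding objects over $\Z_p$, and $\THH$ is $p$-completed. Put $X=\tau_IC$.

We use the cyclotomic Frobenius with coefficients \cite{NikolausScholze,KMN}. This is a natural map $\THH(A,N)\to\THH(A,N^{\otimes p})^{tC_p}$. For $N=A$ it is equivariant along $\T\cong\T/C_p$. For a free bimodule over the sphere spectrum it is the Tate diagonal. Composing it with the natural map to Hochschild homology over $\Z_p$, we obtain a transformation
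\[
\psi_N\colon\THH(A,N)\longrightarrow G(N)
\]
between exact functors of $N\in\cd(A^e)$.

By B\"okstedt's computation \cite{Bokstedt}, $\pi_n\THH(\Z_p)=0$ for $0<n<2p-1$. The complex $C(A,N)$ is obtained from $\THH(A,N)$ by base change along $\THH(\Z_p)\to\Z_p$. So if $N$ is a bounded below complex of finitely generated projective bimodules in non-negative degrees, then $\THH(A,N)\to C(A,N)$ is bijective on $\pi_n$ for $n\leq2p-2$, and the same holds modulo $p$. Thus $\psi_A$ and the map $C\to X$ give homomorphisms
\[
c\colon H_n/p\longrightarrow\pi_nX^{tC_p}=\HP_n(X\otimes\F_p)\qquad(n\leq2p-2).
\]

(1) \emph{We have $cB=\pm t^{-1}\beta c$ on $H_n$ for $n\leq2p-3$.} This follows from the equivariance of $\psi_A$ and Lemma~\ref{lem:tate}(b).

(2) \emph{Let $N$ be a complex of finitely generated projective bimodules concentrated in $[0,2p-4]$. Then $\psi_N$ induces an isomorphism}
\[
\bigoplus_n\pi_n\big(C(A,N)\otimes\F_p\big)\otimes\F_p[t^{\pm1}]\longrightarrow\pi_*G(N).
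\]
Indeed, $G(N)$ is a module over $\Z_p^{tC_p}$, whose homotopy ring is $\F_p[t^{\pm1}]$. Fix an extension of the unit of this ring spectrum to the mod $p$ Moore spectrum. It extends $\psi_N$ to a natural map $\THH(A,N)/p\to G(N)$, which defines the displayed homomorphism. By the five lemma, applied to the stupid filtration of $N$, we may assume that $N$ is a projective bimodule. Passing to retracts, we may take $N=A\otimes_{\Z_p}A$. Then $C(A,N)=A$, and $G(N)$ is the Tate construction of the $p$-th tensor power of $A$ over $\Z_p$. The map on $\pi_0$ is $a\mapsto a^{\otimes p}$. If $(a_i)$ is a basis of $A$, this tensor power is the sum of a free $\Z_p[C_p]$-module and of the trivial module with basis $(a_i^{\otimes p})$. The claim follows.

(3) \emph{The map $\bigoplus H_n/p\to\HP_\ev(X\otimes\F_p)$ induced by $c$, where $n$ runs over the even integers in $[0,4K-2]$, has kernel of dimension at most $q$.} Let $N$ be the part of the periodic resolution of $A$ in degrees $[0,4K-1]$. There is a triangle
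\[
N\longrightarrow A\xrightarrow{\ \eta^K\ }A[4K]\longrightarrow N[1],
\]
and $\pi_n(C(A,N)\otimes\F_p)=H_n/p$ for $n\leq4K-2$. By (2) and naturality, it is enough to bound the kernel of $\pi_0G(N)\to\pi_0X^{tC_p}$. As $G$ is exact, $G(N)=Y^{tC_p}$, where $Y$ is the fibre of the map $C\to C[4Kp]$ given by \eqref{eq:power} for $f=\eta^K$. This map is bijective on homology in degrees greater than $4Kp$ and injective in degree $4Kp$. So the fibre of $Y\to C\to X$ has a single homology group, a quotient of $H_0$ with trivial action of $C_p$. Each of its Tate groups has dimension at most $q$.

(4) \emph{Conclusion.} By (1) and (3), the right-hand side of the asserted inequality is at most the rank of
\[
\beta\colon\HP_\od(X\otimes\F_p)\longrightarrow\HP_\ev(X\otimes\F_p).
\]
This rank is the number of elementary divisors of valuation one of the restriction of $\del$ to the odd part of $H_I$. The left-hand side is the number of its non-zero elementary divisors of positive valuation.
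\end{proof}

\subsection{The theorem}

\begin{theorem}\label{thm:cyclic}
Let $A$ be a symmetric $k$-algebra with $\Omega^4_{A^e}(A)\cong A$.
\begin{itemize}
\item[(a)] If $n$ is odd and $x\in\HH_n(A)$ satisfies $Bx=0$, then $x$ lies in the image of $\HC_{n-1}(A)$.
\item[(b)] $\HH_3(A)$ is the sum of the images of $\HC_2(A)$ and of $\HH_3(A,\rad A)$.
\end{itemize}
\end{theorem}
\begin{proof}
Identify $H_{n+4j}$ with $H_n$ by the cap product, for $n\geq1$. By Proposition~\ref{prop:normal}, the following hold up to sign, over $k$ and hence over $R$:
\begin{itemize}
\item[-] $B\colon H_{4j+1}\to H_{4j+2}$ is given by a matrix $B_j=B_0+j(B_1-B_0)$, for $j\geq0$;
\item[-] $B\colon H_{4j-1}\to H_{4j}$ is $j$ times a fixed matrix of rank $l$, for $j\geq1$.
\end{itemize}
Let $g$ be the generic rank of $B_j$. Choose $J\geq1$ such that for all $j\geq J$ the complexes $E_j$ and $T_0/T_j$ are acyclic over $k$ and $\rk_kB_j=g$. By Proposition~\ref{prop:acyclic}, every sufficiently large $J$ will do. Put
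\[
\rho=r^\od_k([1,4J]),\qquad\sigma=\sum_{\substack{n\text{ odd}\\ n<4J}}\rk_k(B|_{H_n})=Jl+\sum_{j=0}^{J-1}\rk_kB_j.
\]
We have $\rho\geq\sigma$ by \eqref{eq:superadditive}, and we shall prove that equality holds.

Fix $K>J+1$. By Cassels' embedding theorem \cite{Cassels}, there are infinitely many primes $p$ with an embedding $R\to\Z_p$ which takes a given finite set of non-zero elements to units. So we can choose such an embedding with $4K\leq2p-4$, for which $r^\od_{\F_p}([1,4J])=\rho$ and $B|_{H_n}$ has the same rank over $\F_p$ as over $k$ for all $n\leq4K$. Put $I=[0,4Kp-1]$.

(1) \emph{We have $r^\od_k(I)\leq\rho+Kp(g+l)$.} The left-hand side is at most the rank of $\del$ on the odd part of $T_0/T_{Kp}$. This complex is an iterated extension of the acyclic complexes $T_0/T_J$ and $E_j$, $J\leq j<Kp$. Such ranks are additive in extensions of acyclic complexes. The contribution of $T_0/T_J$ is at most $\rho$. That of $E_j$ is at most $g+l$, since the image of the odd part lies in $BH_{4j+1}\oplus(H_{4j+4}/V_{j+1})$.

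(2) \emph{We have $r^\od_{\F_p}(I)\geq K\big(\rho-\sigma+(p-1)(g+l)\big)$.} Some minor of $B_j$ of size $g$ is a non-zero polynomial in $j$ over $\F_p$, of degree at most $g$. It vanishes at $j$ to order at least $g-\rk_{\F_p}B_j$. Hence
\begin{equation}\label{eq:pencil}
\sum_{j=0}^{p-1}\rk_{\F_p}B_j\geq(p-1)g.
\end{equation}
For each $m\in[0,K-1]$, consider the following disjoint subintervals of $I$:
\begin{itemize}
\item[-] the interval $[4mp+1,4mp+4J]$;
\item[-] the intervals $[4j+1,4j+2]$ with $mp+J\leq j<(m+1)p$;
\item[-] the intervals $[4j-1,4j]$ with $mp+J<j<(m+1)p$.
\end{itemize}
By Lemma~\ref{lem:periodic}, the first one has $r^\od_{\F_p}$ equal to $\rho$. By \eqref{eq:pencil}, those of the second kind contribute at least $(p-1)g-(\sigma-Jl)$. Those of the third kind contribute $(p-J-1)l$. Now apply \eqref{eq:superadditive}.

(3) \emph{We have $\rho=\sigma$.} In Proposition~\ref{prop:frobenius}, the terms with $n=4j+1$ and $n=4j+3$ add up to $g+l$ whenever $J\leq j\leq K-2$. Together with (1) and (2) this gives
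\[
(K-J-1)(g+l)-q\ \leq\ \rho+K(g+l)-K(\rho-\sigma).
\]
Thus $K(\rho-\sigma)\leq\rho+(J+1)(g+l)+q$. The right-hand side does not depend on $K$, and $K$ is arbitrarily large. So $\rho=\sigma$.

(4) \emph{Proof of (a).} By (3), the kernels of $\del$ and of $B$ on the odd part of $H_{[1,4J]}$ have the same dimension. The lowest component of a $\del$-cycle is killed by $B$. Comparing dimensions, every odd homogeneous element killed by $B$ is the lowest component of a $\del$-cycle in $H_{[1,4J]}$. This holds for all large $J$, and the spaces involved are finite-dimensional. So $x$ is the lowest component of a cycle in $\prod_{i\geq n}H_i$. By \eqref{eq:goodwillie} this cycle is $\del y$ for some $y$. The components of $y$ of degree less than $n$ define a class in $\HC_{n-1}(A)$, and its image under Connes' map is $x$.

(5) \emph{Proof of (b).} We have $H_3=\zeta\tH^0$ and $B(\zeta z)=\pm\zeta D(z)$ for $z\in\tH^0$. By Proposition~\ref{prop:normal}, $H_3=\ker(B|_{H_3})+\fs H_3$. The first summand is the image of $\HC_2(A)$ by (a). The second lies in the image of $\HH_3(A,\rad A)$, because multiplication by a central element of $\soc A$ factors through $\rad A$.
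\end{proof}

\section{Quivers with potential and Amiot's conjecture}

In this section we turn classes in $\HC_2(A)$ into potentials, pass from symmetric to self-injective algebras, and prove Theorems~\ref{thm:main-1} and~\ref{thm:main-2}.

\subsection{From cyclic homology to potentials}

Let $A=kQ/I$ with $I$ admissible, and let $\fm\subset kQ$ be the arrow ideal. We call $\zeta\in\HH_3(A)$ \emph{non-degenerate} if the cap product
\[
-\cap\zeta\colon\HH^2(A,N)\longrightarrow\HH_1(A,N)
\]
is injective for every simple bimodule $N$. If $\zeta$ comes from $\HH_3(A,\rad A)$, then this map is zero, since $\rad A$ annihilates $N$. So adding such a class does not affect non-degeneracy.

The next lemma is an elementary counterpart of Van den Bergh's construction of potentials from exact Calabi--Yau structures \cite{VandenBergh}.

\begin{lemma}\label{lem:potential}
If the image of $\HC_2(A)\to\HH_3(A)$ contains a non-degenerate class, then $A\cong\widehat J(Q,W)$ for some potential $W$ on $Q$.
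\end{lemma}
\begin{proof}
The algebra $F=kQ$ is quasi-free. By Quillen's formula \cite{Quillen,CuntzQuillen}, there is an isomorphism
\[
\HC_2(F/I)\cong\ker\big(F/(I^2+[F,F])\longrightarrow\HH_1(F,F/I)\big),
\]
natural in the ideal $I$. The class of a linear combination $W$ of cycles lies in this kernel if and only if all its cyclic derivatives $\del_aW$ belong to $I$. Let $W$ represent a class $x$ whose image $\zeta\in\HH_3(A)$ is non-degenerate. We claim that the $\del_aW$ generate $I$ modulo $\fm I+I\fm$. By Nakayama's lemma they then generate a dense subideal of the closure of $I$ in the complete path algebra, and the lemma follows.

Suppose that the claim is false. Then there is an ideal $I'$ of codimension one in $I$ which contains $\fm I+I\fm$ and all the $\del_aW$. Put $A'=F/I'$ and $N=I/I'$, and let $s\colon A'\to A$ be the projection. The square-zero extension $s$ does not split, since $N\subseteq\rad^2A'$. So its class $\xi\in\HH^2(A,N)$ is non-zero, whereas $s^*\xi=0$. By the naturality of Quillen's formula, $x$ lifts to $\HC_2(A')$. Hence $\zeta=s_*\zeta'$ for some $\zeta'\in\HH_3(A')$. Then $\xi\cap\zeta=s_*(s^*\xi\cap\zeta')=0$, a contradiction.
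\end{proof}

\subsection{Self-injective algebras}

\begin{proposition}\label{prop:self-injective}
Let $A$ be a basic self-injective algebra whose Nakayama automorphism has finite order in the group of outer automorphisms. If $\Omega^4_{A^e}(A)$ is stably isomorphic to $A^\vee$, then $A$ is Jacobian.
\end{proposition}
\begin{proof}
A simple block is Jacobian, so we may assume that $A$ has no simple blocks. As $A^e$ is self-injective, Tate duality gives a natural isomorphism
\[
\HH_3(A)\cong\underline{\Hom}_{A^e}(A^\vee,\Omega^4A).
\]
Let $\zeta\in\HH_3(A)$ correspond to a stable isomorphism. Up to sign, the cap product with $\zeta$ is the induced bijection
\[
\widehat{\Ext}{}^2_{A^e}(A,N)\longrightarrow\widehat{\Ext}{}^{-2}_{A^e}(A^\vee,N)=\HH_1(A,N).
\]
So $\zeta$ is non-degenerate.

(1) \emph{We may choose a Nakayama automorphism $\nu$ of finite order.} Take any Nakayama automorphism. The Zariski closure of the group it generates is a commutative algebraic group, whose identity component is divisible and consists of inner automorphisms. So every component of this group contains an element of finite order, and the claim follows. Let $\varphi$ be a Frobenius form with $\varphi(ab)=\varphi(b\nu(a))$. Then $\varphi\nu=\varphi$. Put $\Gamma=\langle\nu\rangle$.

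(2) \emph{$\Gamma$ acts trivially on $\HH_3(A)$.} Neither $A^\vee$ nor $\Omega^4A$ has a projective summand, so they are isomorphic. Thus there is an exact sequence of bimodules
\begin{equation}\label{eq:twisted}
0\longrightarrow A^\vee\longrightarrow P_3\longrightarrow P_2\longrightarrow P_1\longrightarrow P_0\longrightarrow A\longrightarrow0
\end{equation}
with the $P_i$ projective. Bimodules which are projective as right modules act on $\HH_*(A)$, additively in exact sequences \cite{Keller}. A projective bimodule acts by zero in positive degrees, because its action is a sum of maps factoring through $\HH_*(k)$. So $A^\vee$ acts as the identity in positive degrees. But $A^\vee$ is the bimodule $A$ twisted by $\nu^{\pm1}$.

(3) \emph{The skew group algebra $A'=A\rtimes\Gamma$ is symmetric, and $\Omega^4(A')\cong A'$ as bimodules.} The form $\sum_\gamma a_\gamma\gamma\mapsto\varphi(a_\nu)$ is symmetrising. As $|\Gamma|$ is invertible, the minimal projective resolution of the bimodule $A$ can be made $\Gamma$-equivariant. By (2), averaging a representative of $\zeta$ gives a $\Gamma$-equivariant map $A^\vee\to\Omega^4A$ in the same stable class, and hence an equivariant isomorphism. So we may take \eqref{eq:twisted} to be equivariant.

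The functor $N\mapsto N\rtimes\Gamma$, from equivariant $A$-bimodules to $A'$-bimodules, is exact and preserves projectivity. The bimodule $A^\vee$ is freely generated on either side by the Casimir element of $\varphi$. This element is $\Gamma$-invariant, and it commutes with $A$ up to the twist by $\nu^{\pm1}$. Its product with the appropriate element $\nu^{\mp1}\in\Gamma$ is therefore a central free generator of $A^\vee\rtimes\Gamma$. So $A^\vee\rtimes\Gamma\cong A'$. Applying the functor to \eqref{eq:twisted} gives the claim, since $A'$ has no simple blocks.

(4) \emph{Conclusion.} The Hochschild and cyclic homology of $A'$ decompose according to the elements of $\Gamma$, compatibly with Connes' map \cite{Lorenz}. The summands at the identity are the coinvariants $\HH_*(A)_\Gamma$ and $\HC_*(A)_\Gamma$. Likewise, $\rad A'=(\rad A)\rtimes\Gamma$, and the summand of $\HH_*(A',\rad A')$ at the identity is $\HH_*(A,\rad A)_\Gamma$. Apply Theorem~\ref{thm:cyclic}(b) to $A'$ and project to these summands. By (2), we find that $\zeta$ is the sum of a class coming from $\HC_2(A)$ and a class coming from $\HH_3(A,\rad A)$. The first of these classes is non-degenerate, and Lemma~\ref{lem:potential} applies.
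\end{proof}

\subsection{Cluster categories}

We recall two results.

For a Jacobi-finite quiver with potential, $\cc_{(Q,W)}$ is a Hom-finite, idempotent-complete, algebraic 2-Calabi--Yau category. It has a canonical cluster-tilting object with endomorphism algebra $\widehat J(Q,W)$ \cite{Amiot09,KellerYang}.

Next, let $\ct$ be a Hom-finite, idempotent-complete, algebraic triangulated category, with a basic cluster-tilting object $M$ such that $\Sigma^2M\cong M$. Put $A=\End_\ct(M)$ and $N=\Hom_\ct(M,\Sigma^{-2}M)$. By \cite[Theorem A]{JassoMuro}, the bimodule $N$ is invertible and stably isomorphic to $\Omega^4_{A^e}(A)$, and the pair $(A,N)$ determines $(\ct,M)$ up to triangle equivalence.

If $\ct$ is 2-Calabi--Yau, then $\Sigma^2M\cong M$ if and only if $A$ is self-injective \cite[Proposition 3.6]{IyamaOppermann}. In this case $N$ is the inverse of $\Hom_\ct(M,\Sigma^2M)\cong DA$, that is,
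\begin{equation}\label{eq:serre}
N\cong A^\vee.
\end{equation}

\begin{theorem}\label{thm:amiot}
Let $\ct$ be a Hom-finite, idempotent-complete, algebraic 2-Calabi--Yau triangulated $k$-category with a basic cluster-tilting object $M$. Assume that $A=\End_\ct(M)$ is self-injective and that its Nakayama automorphism has finite order in the group of outer automorphisms. Then there is a Jacobi-finite quiver with potential $(Q,W)$ and a triangle equivalence $\cc_{(Q,W)}\to\ct$ taking the canonical cluster-tilting object to $M$.
\end{theorem}
\begin{proof}
By \eqref{eq:serre} and Proposition~\ref{prop:self-injective}, we have $A\cong\widehat J(Q,W)$ for some $(Q,W)$. Applying \eqref{eq:serre} to $\cc_{(Q,W)}$ as well, we see that both categories correspond to the pair $(A,A^\vee)$. The theorem of Jasso and Muro gives the equivalence.
\end{proof}

\begin{theorem}\label{thm:characterisation}
Conditions {\rm(i)--(iv)} of Theorem~\ref{thm:main-2} are equivalent for every basic self-injective algebra whose Nakayama automorphism has finite order in the group of outer automorphisms.
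\end{theorem}
\begin{proof}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) follow from the two results just recalled, and (iii)$\Rightarrow$(i) is Proposition~\ref{prop:self-injective}. If (ii) holds, then Yang's functor $\ct\to\ch^{[-1,0]}(\proj A)$ is an equivalence taking $M$ to $A$ \cite[Theorem 1.2(a)]{Yang}, which gives (iv). Finally, (iv) implies (ii) by definition.
\end{proof}

\begin{remark}
\mbox{}
\begin{itemize}
\item[(a)] By \cite{KellerLiu}, the category $\cc_{(Q,W)}$ has an enhancement with a right 2-Calabi--Yau structure. So under the assumptions of Theorem~\ref{thm:amiot}, the existence of such a structure is a consequence of Serre duality. We do not claim that every given Serre duality on $\ct$ lifts to one.
\item[(b)] Over $\mathbb{C}$, Theorem~\ref{thm:characterisation} shows that the local symmetric algebras whose period divides four are among the Jacobi algebras of noncommutative power series. These are the algebras studied in connection with threefold flops by Brown and Wemyss \cite{BrownWemyss} and by Bi \cite{Bi}, where the potential is part of the data.
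\end{itemize}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Amiot09} C. Amiot, \emph{Cluster categories for algebras of global dimension 2 and quivers with potential}, Ann. Inst. Fourier \textbf{59} (2009), 2525--2590.

\bibitem{Amiot11} C. Amiot, \emph{On generalized cluster categories}, Representations of algebras and related topics, Eur. Math. Soc., 2011, 1--53.

\bibitem{Barannikov} S. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. \textbf{21} (1994), 93--115.

\bibitem{Bi} S. Bi, \emph{On the Type E case of the Brown Wemyss realization conjecture}, arXiv:2611.25467.

\bibitem{BHS} G. Bobi\'nski, C. Hartung and J. Schr\"oer, \emph{E-symmetric algebras II}, arXiv:2611.13889.

\bibitem{Bokstedt} M. B\"okstedt, \emph{The topological Hochschild homology of $\Z$ and $\Z/p$}, preprint, Universit\"at Bielefeld, 1985.

\bibitem{BrownWemyss} G. Brown and M. Wemyss, \emph{Local normal forms of noncommutative functions}, arXiv:2111.05900; \emph{The classification of smooth 3-fold flops}, arXiv:2610.31073.

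\bibitem{Cassels} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976), 193--198.

\bibitem{CuntzQuillen} J. Cuntz and D. Quillen, \emph{Cyclic homology and nonsingularity}, J. Amer. Math. Soc. \textbf{8} (1995), 373--442.

\bibitem{Enomoto} H. Enomoto, \emph{A counterexample to the periodicity conjecture for finite-dimensional algebras}, arXiv:2609.09732.

\bibitem{Goodwillie} T. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology \textbf{24} (1985), 187--215.

\bibitem{IyamaOppermann} O. Iyama and S. Oppermann, \emph{Stable categories of higher preprojective algebras}, Adv. Math. \textbf{244} (2013), 23--68.

\bibitem{JassoMuro} G. Jasso and F. Muro, \emph{The derived Auslander--Iyama correspondence}, with an appendix by B. Keller, arXiv:2208.14413.

\bibitem{JassoMuroII} G. Jasso and F. Muro, \emph{The derived Auslander--Iyama correspondence II: bimodule Calabi--Yau structures}, arXiv:2509.22625.

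\bibitem{KalckYang} M. Kalck and D. Yang, \emph{Relative singularity categories III: cluster resolutions}, preprint, 2020.

\bibitem{Kaledin} D. Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, Pure Appl. Math. Q. \textbf{4} (2008), 785--875.

\bibitem{Keller} B. Keller, \emph{Invariance and localization for cyclic homology of DG algebras}, J. Pure Appl. Algebra \textbf{123} (1998), 223--273.

\bibitem{KellerLiu} B. Keller and J. Liu, \emph{On Amiot's conjecture}, arXiv:2311.06538.

\bibitem{KellerReiten} B. Keller and I. Reiten, \emph{Acyclic Calabi--Yau categories}, Compos. Math. \textbf{144} (2008), 1332--1348.

\bibitem{KellerYang} B. Keller and D. Yang, \emph{Derived equivalences from mutations of quivers with potential}, Adv. Math. \textbf{226} (2011), 2118--2168.

\bibitem{KMN} A. Krause, J. McCandless and T. Nikolaus, \emph{Polygonic spectra and TR with coefficients}, arXiv:2302.07686.

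\bibitem{Ladkani} S. Ladkani, \emph{2-CY-tilted algebras that are not Jacobian}, arXiv:1403.6814.

\bibitem{LipshitzTreumann} R. Lipshitz and D. Treumann, \emph{Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double branched covers}, J. Eur. Math. Soc. \textbf{18} (2016), 281--325.

\bibitem{Lorenz} M. Lorenz, \emph{On the homology of graded algebras}, Comm. Algebra \textbf{20} (1992), 489--507.

\bibitem{Mathew} A. Mathew, \emph{Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. \textbf{24} (2020), 2675--2708.

\bibitem{NikolausScholze} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem{Polya} G. P\'olya, \emph{Zur arithmetischen Untersuchung der Polynome}, Math. Z. \textbf{1} (1918), 143--148.

\bibitem{Quillen} D. Quillen, \emph{Cyclic homology and algebra extensions}, $K$-Theory \textbf{3} (1989), 205--246.

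\bibitem{RiveraWang} M. Rivera and Z. Wang, \emph{Singular Hochschild cohomology and algebraic string operations}, J. Noncommut. Geom. \textbf{13} (2019), 297--361.

\bibitem{Tomonaga} R. Tomonaga, \emph{Auslander correspondence for higher stable dg categories and cluster Morita theory}, arXiv:2608.30740.

\bibitem{VandenBergh} M. Van den Bergh, \emph{Calabi--Yau algebras and superpotentials}, Selecta Math. \textbf{21} (2015), 555--603.

\bibitem{Wang} Z. Wang, \emph{Gerstenhaber algebra and Deligne's conjecture on the Tate--Hochschild cohomology}, Trans. Amer. Math. Soc. \textbf{374} (2021), 4537--4577.

\bibitem{Yang} D. Yang, \emph{From objects finitely presented by a rigid object in a triangulated category to 2-term complexes}, with an appendix by O. Iyama, arXiv preprint, September 2025.

\end{thebibliography}

\end{document}
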